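\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\renewcommand{\labelenumi}{(\alph{enumi})}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\fsp}{\mathfrak{sp}}
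\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cyc}{\mathop{\mathfrak{S}}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Gtwo}{\mathrm{G}_2}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{The decomposition of Riemannian manifolds\\ with parallel torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\nabla$ be a metric connection with parallel torsion on a Riemannian
manifold $M$. No assumption is made on the algebraic type of the torsion or on
the holonomy. We first show that the torsion singles out an orthogonal
decomposition of the tangent space, and that it couples each distinguished
summand to the remainder only through a real division algebra. From this we
obtain a homogeneous space $G/K$ and finitely many ``blocks''. A block is a
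Riemannian, K\"ahler, nearly K\"ahler or nearly parallel $\Gtwo$-manifold, or
is locally a canonical bundle over a K\"ahler, hyperk\"ahler or
quaternion-K\"ahler manifold. Our main result is an analogue of the theorems of
de\,Rham and Berger: if $M$ is complete and simply connected, then it is the
quotient of the product of the blocks and $G/K$ by a group
$\R^a\times\Sp(1)^b$, with an explicit metric and connection. The same holds
locally without completeness, and every such quotient has parallel torsion. In
particular, this classifies the geometries with parallel skew torsion in terms
of naturally reductive spaces and the classical special geometries.
\end{abstract}

\section{Introduction}
Let $M$ be a connected Riemannian manifold and $\nabla$ a metric connection on
$TM$. Its torsion and curvature are
\[
T(X,Y)=\nabla_XY-\nabla_YX-[X,Y]\;,\qquad
R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}\;.
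\]

\begin{definition}
The pair $(M,\nabla)$ is a \emph{geometry with parallel torsion} if
$\nabla T=0$. The torsion is \emph{skew} if $\ip{T(X,Y)}{Z}$ is a 3-form. An
\emph{isomorphism} is an isometry which preserves the connections.
\end{definition}

\begin{example}[Homogeneous spaces, see~\cite{AS,No}]\label{ex:hom}
The canonical connection of a reductive Riemannian homogeneous space satisfies
$\nabla T=0$ and $\nabla R=0$. Conversely, these two equations imply local
homogeneity. The torsion is skew if and only if the space is naturally
reductive.
\end{example}

\begin{example}[Special geometries, see~\cite{AD,FI}]
Sasakian, 3-$(\alpha,\delta)$-Sasakian, nearly K\"ahler and nearly parallel
$\Gtwo$-manifolds carry canonical connections with parallel skew torsion. In
general they are not locally homogeneous.
\end{example}

For $T=0$, the theorems of de\,Rham and Berger reduce a complete, simply
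connected manifold to a symmetric space and to irreducible factors whose
holonomy is taken from a short list. For $T\neq0$ the first of these theorems
fails.

\begin{example}\label{ex:nonproduct}
The following geometries have reducible holonomy, but in general they are not
locally products.
\begin{enumerate}
\item A Sasakian circle bundle over a product of K\"ahler manifolds.
\item The nearly K\"ahler twistor space of a positive quaternion-K\"ahler
manifold.
\item The warped product $\R\times_{e^s}B$ over any Riemannian manifold $B$,
with the metric connection for which $\partial_s$ is parallel and
$T(X,Y)=ds(X)\,Y-ds(Y)\,X$.
\end{enumerate}
\end{example}

Thus one has to find out in which ways irreducible geometries can be coupled.
Cleyton and Swann~\cite{CS} settled the case of irreducible holonomy, and
Nagy~\cite{Na} decomposed the nearly K\"ahler manifolds. For skew torsion,
Cleyton, Moroianu and Semmelmann~\cite{CMS} constructed a local Riemannian
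submersion with totally geodesic fibres onto a smaller geometry. They obtained
the local classification in the case where this submersion is a principal
bundle. Moroianu and Schwahn~\cite{MS} developed such submersions further,completed the list of~\cite{CS} and treated almost irreducible torsion.
Moroianu and Pilca~\cite{MP} classified the complete, simply connected
geometries whose torsion has non-zero vectorial and no twistorial part. For low
dimensions see~\cite{AFF}. To my knowledge, the general problem has remained
open, even locally and even for skew torsion.

We solve it here for arbitrary torsion, both locally and globally. Every
geometry is glued from one homogeneous space and from blocks of six types. In
view of Example~\ref{ex:hom} the homogeneous space is arbitrary, and we do not
try to classify it. Nor do we classify the individual blocks, which include all
Riemannian manifolds.

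The method has an analogue in Jentsch's work~\cite{J} on parallel submanifolds
$M_1\times\cdots\times M_r$ of symmetric spaces. He lets the irreducible
holonomy factors act one at a time, which brings the second fundamental form
into block form. In each block he then subtracts its projection onto a holonomy
algebra and finds the remainder in a very small centralizer; this leads to
homogeneity. We treat the torsion in a similar way. Since no product structure
is given in advance, we use instead the splitting under the Berger ideal of the
stabilizer of $T$. The Berger ideal is a main tool of~\cite{CS}. Our gluing
construction extends the bundle constructions of~\cite{CMS}; for naturally
reductive spaces compare also~\cite{St}.

\subsection*{Plan of the article}
Section~\ref{se:overview} contains the definitions and all statements; the main
result is Theorem~\ref{th:main}. The proofs occupy
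Sections~\ref{se:3}--\ref{se:6}. The appendix collects the facts which we need
on irreducible holonomy representations.

\section{Overview}\label{se:overview}
For a skew bilinear map $b$ and a vector valued 1-form $\alpha$, we write
$b(\alpha,\alpha)$ for the 2-form $(X,Y)\mapsto b(\alpha X,\alpha Y)$. This
also applies to Lie brackets. If $\alpha$ takes values in endomorphisms, then
$(\alpha\wedge\theta)(X,Y):=\alpha(X)\theta(Y)-\alpha(Y)\theta(X)$. Cyclic sums
are denoted by $\cyc$. Given a coframe with values in a vector space $\fa$, the
\emph{constant field} $\hat a$ is the vector field on which the coframe takes
the value $a\in\fa$.

\subsection{The decomposition determined by the torsion}
Let $V$ be a Euclidean space and $T:V\times V\to V$ a skew bilinear map. Let
$\fh\subset\so(V)$ be its stabilizer, and put
\[
\cK(\fh):=\big\{\,C\in\Lambda^2V^*\otimes\fh\ \big|\ \cyc C(x,y)z=0\,\big\}\;.
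\]
The values of all $C\in\cK(\fh)$ span an ideal $\fn\subset\fh$, the
\emph{Berger ideal}.

\begin{theorem}\label{th:decomposition}
\begin{enumerate}
\item There are an orthogonal $\fh$-invariant decomposition
$V=W\oplus V_1\oplus\cdots\oplus V_r$ and a splitting
$\fn=\fn_1\oplus\cdots\oplus\fn_r$ such that $\fn_i\neq0$ acts irreducibly on
$V_i$ and trivially on $V_i^\bot$.
\item We have $T(W,W)\subset W$, $T(V_i,V_i)\subset V_i\oplus W$ and
$T(V_i,V_j)=0$ for $i\neq j$. Let $D_i\cong\R,\C$ or $\HH$ be the algebra of
endomorphisms of $V_i$ which commute with $\fn_i$. There are linear maps
$\tau_i,\sigma_i:W\to D_i$ such that
\begin{equation}\label{eq:tausigma}
T(w,x)=\tau_i(w)\,x\;,\qquad \ip{T(x,y)}{w}=\ip{\sigma_i(w)\,x}{y}
\end{equation}
for all $w\in W$ and $x,y\in V_i$.
\item Let $t_i$ be the $V_i$-component of $T|V_i\times V_i$. Then
$(V_i,\fn_i,t_i)$ occurs in Table~\ref{ta:types}.
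\end{enumerate}
\end{theorem}

\begin{table}[ht]
\centering
\begin{tabular}{c|c|c|l|c|c}
type & $V_i$ & $\fn_i$ & $t_i$ & $\fe_i$ & $\fd_i$\\ \hline
($\R$) & $\R^m$, $m\geq3$ & $\so(m)$ & $0$ & $\R$ & $0$\\
($\C$) & $\C^m$ & $\fu(m)$ & $0$ & $\R$ & $\R J$\\
($\HH$) & $\HH^m$ & $\fsp(m)$ & $0$ & $\HH$ & $\mathrm{Im}\,\HH$\\
(Lie) & compact simple & $\ad V_i$ & the Lie bracket & $\R$ & $0$\\
 & Lie algebra & & & & \\
(NK) & $\C^3$ & $\su(3)$ & an invariant 3-form $\neq0$ & $0$ & $0$\\
($\Gtwo$) & $\R^7$ & $\fg_2$ & an invariant 3-form $\neq0$ & $0$ & $0$
\end{tabular}
\caption{The six types. The subspaces $\fe_i,\fd_i\subset D_i$ are used in
Definition~\ref{de:datum}.}\label{ta:types}
\end{table}

This theorem is proved in Section~\ref{se:3}.

We put $\bar t_i:=t_i$ for the types (NK) and ($\Gtwo$), and $\bar t_i:=0$
otherwise. Let $N_i\subset\mathrm{SO}(V_i)$ be the compact connected group with
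Lie algebra $\fn_i$. Furthermore,
\[
\varpi_i(x,y):=\sum_a\ip{J_ax}{y}\,J_a\in\fd_i\;,
\]
where $J_a$ runs through $J$ for type ($\C$) and through a quaternionic triple
$J_1,J_2,J_3$ for type ($\HH$). For the other types $\varpi_i=0$.

\subsection{Gluing data}
\begin{definition}\label{de:datum}
A \emph{gluing datum} consists of the following.
\begin{enumerate}
\item A real Lie algebra $\fg=\fk\oplus W$, where $\fk$ is a subalgebra with
$[\fk,W]\subset W$, and a $\fk$-invariant scalar product on $W$.
\item Triples $(V_i,\fn_i,t_i)$ from Table~\ref{ta:types}, for $i=1,\ldots,r$.
\item Lie algebra homomorphisms $\rho_i:\fg\to\fe_i$ whose real parts
$\lambda_i$ vanish on $\fk$.
\item Linear maps $\Phi_i:\fd_i\to\fg$ and numbers $c_i\in\R$, with $c_i=0$
unless the type is ($\HH$), such that
\begin{gather}
[\xi,\Phi_i(a)]=\Phi_i\big(2\lambda_i(\xi)\,a+[\rho_i(\xi),a]\big)
\quad\text{for all }\xi\in\fg,\ a\in\fd_i\;,\label{eq:E}\\
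\rho_i\circ\Phi_i=c_i\,\Id\;,\qquad
\rho_j\circ\Phi_i=0\quad\text{for }j\neq i\;.\label{eq:rhoPhi}
\end{gather}
\item For each $i$ of type ($\C$), a $\fk$-invariant linear form $\beta_i$ on
$W$. For the other types, terms containing $\beta_i$ are to be omitted.
\end{enumerate}
\end{definition}

Put $\Omega_i:=\Phi_i\circ\varpi_i$. Since $\varpi_i$ is a multiple of the
projection $\Lambda^2V_i\to\fd_i$, Eq.~\eqref{eq:E} is equivalent to
\begin{equation}\label{eq:E2}
[\xi,\Omega_i(x,y)]=\Omega_i(\rho_i(\xi)x,y)+\Omega_i(x,\rho_i(\xi)y)\;.
\end{equation}
By Eqs.~\eqref{eq:E} and~\eqref{eq:rhoPhi}, the spaces $\fs_i:=\Phi_i(\fd_i)$
are ideals of $\fg$, and $[\fs_i,\fs_j]=0$ for $i\neq j$. If $c_i=0$, then
$\fs_i$ is Abelian. If $c_i\neq0$, then $\rho_i$ maps $\fs_i$ isomorphically
onto $\fsp(1)$, and applying $\rho_i$ to Eq.~\eqref{eq:E} gives $\lambda_i=0$.
Let $G$ and $S_i$ be the simply connected groups of $\fg$ and $\fs_i$, and let
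$K\subset G$ be the connected subgroup with Lie algebra $\fk$. Then
\[
S:=S_1\times\cdots\times S_r\cong\R^a\times\Sp(1)^b\;,
\]
and the inclusions of the $\fs_i$ induce a homomorphism $\iota:S\to G$.

We let $k\in\fk$ act on the orthogonal sum $V:=W\oplus\bigoplus_iV_i$ by
$\ad k$ on $W$ and by $\rho_i(k)$ on $V_i$. The \emph{torsion of the datum} is
the skew map with $T(V_i,V_j)=0$ for $i\neq j$ and
\begin{equation}\label{eq:T}
\begin{gathered}
T(w,w')=-[w,w']_W\;,\qquad T(w,x)=\big(\beta_i(w)J-\rho_i(w)\big)\,x\;,\\
T(x,y)=t_i(x,y)+\Omega_i(x,y)_W
\end{gathered}
\end{equation}
for $w,w'\in W$ and $x,y\in V_i$. Finally, we define $\chi_i:V\to\fn_i$ by
$\chi_i(v):=\beta_i(v_W)J$ for type ($\C$), by $\chi_i(v):=\frac12\ad v_i$ for
type (Lie), and by $\chi_i:=0$ otherwise.

\subsection{Blocks}
\begin{definition}\label{de:block}
A \emph{block} for the index $i$ of a gluing datum is a connected manifold
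$Q_i$ together with a principal $N_i$-bundle $P_i\to Q_i$ and a coframe
$(\theta_i,\upsilon_i,\zeta_i)$ on $P_i$ with values in
$V_i\oplus\fn_i\oplus\fs_i$. We require that the constant fields of $\fn_i$ are
the fundamental fields, and that
\begin{equation}\label{eq:block}
\begin{aligned}
d\theta_i+(\upsilon_i+\rho_i(\zeta_i))\wedge\theta_i
 &=\bar t_i(\theta_i,\theta_i)\;,\\
d\upsilon_i+[\upsilon_i,\upsilon_i]&=C_i(\theta_i,\theta_i)\;,\\
d\zeta_i+[\zeta_i,\zeta_i]&=\Omega_i(\theta_i,\theta_i)
\end{aligned}
\end{equation}
for some function $C_i:P_i\to\Lambda^2V_i^*\otimes\fn_i$. The block is
\emph{complete} if the metric $|\theta_i|^2+|\zeta_i|^2$ on $Q_i$ is complete.
\end{definition}

The constant fields of $\fs_i$ define a locally free action of $\fs_i$ on
$Q_i$. For a complete block it integrates to a right action of $S_i$.

Blocks are familiar objects. The metric $|\theta_i|^2$ descends to the local
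orbit spaces $B$ of this action, and $\zeta_i$ is a connection form over $B$
with curvature $\Omega_i$. If $\bar t_i=0$, then $\upsilon_i+\rho_i(\zeta_i)$ is
the Levi Civita connection of $B$. Conversely, $P_i$ is recovered as the bundle
of adapted frames of $\ker\zeta_i$. Hence, up to constant rescalings, the blocks
are the following manifolds (cf.~\cite{AD,Be,FI}).
\begin{itemize}
\item Type ($\R$): oriented Riemannian manifolds.
\item Type ($\C$): K\"ahler manifolds if $\Phi_i=0$, and Sasakian manifolds
otherwise.
\item Type ($\HH$) with $c_i\neq0$: manifolds which are locally the bundle of
quaternionic triples over a quaternion-K\"ahler manifold, whose non-zero scalar
curvature is prescribed by $c_i$. In dimension four, ``quaternion-K\"ahler''
means Einstein and half conformally flat.
\item Type ($\HH$) with $c_i=0$: manifolds which are locally an $\R^k$-bundle,
$0\leq k\leq3$, over a hyperk\"ahler manifold, with $k$ linearly independent
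K\"ahler forms as curvature.
\item Type (Lie): Riemannian manifolds with holonomy in $\Ad L$, for a compact
simple group $L$. These are the oriented 3-manifolds and, for $\dim L>3$, spaces
which are flat or locally homothetic to $L$ or $L^\C/L$.
\item Types (NK) and ($\Gtwo$): strict nearly K\"ahler 6-manifolds and proper
(i.e.\ not torsion-free) nearly parallel $\Gtwo$-structures.
\end{itemize}
The blocks of type ($\HH$) with $\dim\fs_i=3$ are the
3-$(\alpha,\delta)$-Sasakian manifolds of~\cite{AD}; the degenerate ones
correspond to $c_i=0$.

\subsection{The gluing construction}
Let a gluing datum and a block for each $i$ be given. On
$\hat P:=P_1\times\cdots\times P_r\times G$ we introduce the forms
\begin{gather}
\hat\theta_i:=\rho_i(g)^{-1}\theta_i\;,\qquad
\hat\eta:=\Ad(g)^{-1}\sum_i\zeta_i+g^{-1}dg\;,\label{eq:hat1}\\
\hat\theta:=\hat\eta_W+\sum_i\hat\theta_i\;,\qquad
\hat\omega:=\hat\eta_\fk+\sum_i\big(\upsilon_i+\chi_i(\hat\theta)\big)\;.
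\label{eq:hat2}
\end{gather}
We regard $\hat\theta$ and $\hat\omega$ as forms with values in $V$ and
$\so(V)$. A \emph{transversal} is a submanifold of $\hat P$ on which
$\hat\theta$ is a coframe. There is one through every point.

\begin{theorem}\label{th:gluing}
\begin{enumerate}
\item On a transversal, the metric $|\hat\theta|^2$ and the connection form
$\hat\omega$ define a geometry with parallel torsion. Its torsion is given by
Eq.~\eqref{eq:T}.
\item Suppose that the blocks are complete and that $K$ is closed. Let $S$ act
on $\hat M:=Q_1\times\cdots\times Q_r\times G/K$ by
\[
(q_1,\ldots,q_r,gK)\cdot s:=(q_1s_1,\ldots,q_rs_r,\iota(s)^{-1}gK)\;.
\]
If the orbits are the fibres of a submersion onto a manifold $\hat M/S$, then
the geometries of~(a) fit together to a geometry with parallel torsion on
$\hat M/S$.
\end{enumerate}
\end{theorem}

This theorem is proved in Section~\ref{se:4}.

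\begin{example}[Continuation of Example~\ref{ex:nonproduct}]
In~(a) we have $\fg=W=\R$ and Sasakian blocks, and the construction is their
join. In~(b) we have $G/K=\Sp(1)/\mathrm{U}(1)$ and one block of type ($\HH$).
In~(c) we have $\fg=W=\R$, one block of type ($\R$), and $\rho_1\neq0$. In
general, the real parts $\lambda_i$ account for all warping.
\end{example}

\subsection{The classification}
\begin{theorem}[Main Theorem]\label{th:main}
Let $(M,\nabla)$ be a geometry with parallel torsion. There is a gluing datum,
depending only on the torsion tensor at one point, for which the following
holds.
\begin{enumerate}
\item Every point of $M$ has a neighbourhood which is isomorphic to a
transversal, for suitable blocks.
\item If $M$ is complete and simply connected, then $K$ is closed and there are
complete blocks $Q_1,\ldots,Q_r$ such that the hypothesis of
Theorem~\ref{th:gluing}~(b) is satisfied and
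\[
(M,\nabla)\cong(Q_1\times\cdots\times Q_r\times G/K)/S\;.
\]
\end{enumerate}
\end{theorem}

This theorem is proved in Section~\ref{se:5}. Together with
Theorem~\ref{th:gluing}, it says that the torsion determines the homogeneous
space and the types of the blocks, while locally the blocks themselves can be
chosen freely. For $r=0$ we obtain $M=G/K$.

\begin{corollary}[Skew torsion]\label{co:skew}
A complete, simply connected geometry with parallel skew torsion is a product
of factors of the following kinds.
\begin{enumerate}
\item A Riemannian manifold with its Levi Civita connection.
\item A block of type {\rm(Lie)}, with torsion $t_i$.
\item A strict nearly K\"ahler 6-manifold or a nearly parallel
$\Gtwo$-manifold, with its canonical connection.
\item A quotient $(Q_1\times\cdots\times Q_l\times G/K)/S$, where $G/K$ is
naturally reductive with respect to $W$ and each $Q_i$ is Sasakian or
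3-$(\alpha,\delta)$-Sasakian. In these two cases we have, respectively,
\begin{equation}\label{eq:skew}
\begin{gathered}
\rho_i=0\quad\text{and}\quad\beta_i(w)=\ip{\Phi_i(J)_W}{w}\;,\\
\rho_i(w)=-\sum_a\ip{\Phi_i(J_a)_W}{w}\,J_a\qquad(w\in W)\;.
\end{gathered}
\end{equation}
\end{enumerate}
Conversely, all these products have parallel skew torsion. Without completeness
and simple connectivity the same holds locally, with transversals in place of
quotients.
\end{corollary}

\begin{corollary}[Homogeneous models]\label{co:model}
The torsion tensor of any geometry with parallel torsion is also the torsion
tensor of a locally homogeneous geometry with $\nabla T=0$ and $\nabla R=0$.
\end{corollary}

Both corollaries are proved in Section~\ref{se:6}.

\section{Proof of Theorem~\ref{th:decomposition}}\label{se:3}
\begin{proof}[Proof of Parts (a) and (b)]
For~(a): Let $W$ be the subspace annihilated by $\fn$, and split $W^\bot$
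orthogonally into irreducible $\fn$-modules $V_i$. Every $C\in\cK(\fh)$ has the
pair symmetry $\ip{C(x,y)z}{v}=\ip{C(z,v)x}{y}$. Hence $C(x,y)=0$ if $x\in W$,
or if $x$ and $y$ lie in different summands. For $x,y\in V_i$ and $z\bot V_i$,
the Bianchi identity then gives $C(x,y)z=0$. Thus $\fn$ is the direct sum of the
algebras $\fn_i:=\fn\cap\so(V_i)$. Each $\fn_i$ is irreducible on $V_i$ and is
spanned by the values of $\cK(\fn_i)$. The $V_i$ are pairwise non-isomorphic
$\fn$-modules, so the connected group of $\fh$, which normalizes $\fn$,
preserves each of them.

For~(b): We argue as in~\cite[Sec.~3]{J}. Consider a tensor product of summands
of $V$ in which $V_i$ occurs exactly once. As an $\fn_i$-module it is a sum of
copies of $V_i$, and so it carries no invariant linear form. Therefore an
$\fn$-invariant trilinear form on $V$ can be non-zero only on $(W,W,W)$, on
$(V_i,V_i,V_i)$ and on the permutations of $(W,V_i,V_i)$. This gives the stated
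inclusions and Eq.~\eqref{eq:tausigma}. The endomorphisms $\tau_i(w)$ and
$\sigma_i(w)$ commute with $\fn_i$ because $\fn_i$ annihilates $w$.
\end{proof}

By Schur's Lemma, the symmetric elements of $D_i$ are the real scalars. Hence
the imaginary part of $D_i$ consists of its skew elements.

\begin{lemma}\label{le:centralizer}
Suppose that $t_i=0$. Let $D\subset D_i$ be a subalgebra which contains $\R$,
$\tau_i(W)$ and $\sigma_i(W)$. Then $\fn_i$ is the centralizer of $D$ in
$\so(V_i)$.
\end{lemma}
\begin{proof}
The centralizer $\fu$ contains $\fn_i$. By Part~(b), it annihilates $T$ when it
is extended by zero to $V_i^\bot$, so $\fu\subset\fh$. Since $D\cong\R,\C$ or
$\HH$, Lemma~\ref{le:holonomy} shows that $\fu$ is spanned by the values of
$\cK(\fu)\subset\cK(\fh)$. Hence $\fu\subset\fn_i$.
\end{proof}

\begin{proof}[Proof of Part (c)]
If $t_i=0$, apply Lemma~\ref{le:centralizer} with $D=D_i$. If $t_i\neq0$, apply
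Lemma~\ref{le:cubic}.
\end{proof}

\section{Proof of Theorem~\ref{th:gluing}}\label{se:4}
\begin{proof}
For~(a): Since the ideals $\fs_i$ commute, the form $\zeta:=\sum_i\zeta_i$
satisfies $d\zeta+[\zeta,\zeta]=\sum_i\Omega_i(\theta_i,\theta_i)$. The form
$\hat\eta$ is a gauge transform of $\zeta$. Hence the integrated version of
Eq.~\eqref{eq:E2} yields
\begin{equation}\label{eq:glued1}
d\hat\eta+[\hat\eta,\hat\eta]=\sum_i\Omega_i(\hat\theta_i,\hat\theta_i)\;.
\end{equation}
By Eq.~\eqref{eq:rhoPhi} we have
$\rho_i(\hat\eta)=\rho_i(g)^{-1}\rho_i(\zeta_i)\rho_i(g)+\rho_i(g^{-1}dg)$.
Moreover, $\rho_i(g)$ commutes with $\fn_i$, and $\rho_i=0$ if
$\bar t_i\neq0$. Therefore
\begin{equation}\label{eq:glued2}
d\hat\theta_i+(\upsilon_i+\rho_i(\hat\eta))\wedge\hat\theta_i
=\bar t_i(\hat\theta_i,\hat\theta_i)\;.
\end{equation}
For type (Lie) we have
$\frac12\ad\hat\theta_i\wedge\hat\theta_i=t_i(\hat\theta_i,\hat\theta_i)$. So
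Eq.~\eqref{eq:glued2} and the $W$-component of Eq.~\eqref{eq:glued1} combine to
\[
d\hat\theta+\hat\omega\wedge\hat\theta=T(\hat\theta,\hat\theta)\;,
\]
where $T$ is given by Eq.~\eqref{eq:T}. This tensor is invariant under each
$\fn_i$. It is also invariant under $\fk$, by Eq.~\eqref{eq:E2}, by the
conditions on $\rho_i$ and $\beta_i$, and because $\rho_i(\fk)=0$ whenever
$t_i\neq0$. Thus the torsion has constant components and is annihilated by the
values of $\hat\omega$. Hence it is parallel.

For~(b): Put $N:=N_1\times\cdots\times N_r$. The group $S\times N\times K$ acts
locally freely on $\hat P$, and its orbits are the fibres of the submersion
$\hat P\to\hat M/S$. By Eq.~\eqref{eq:block} and Cartan's formula,
$s_i\in S_i$ pulls $(\theta_i,\upsilon_i,\zeta_i)$ back to
$(\rho_i(s_i)^{-1}\theta_i,\upsilon_i,\Ad(s_i)^{-1}\zeta_i)$. Using
Eq.~\eqref{eq:rhoPhi}, we see that $\hat\theta_i$, $\upsilon_i$ and $\hat\eta$
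are $S$-invariant and vanish on the $S$-orbits. With respect to $N\times K$,
the forms $\hat\theta$ and $\hat\omega$ transform as a soldering form and a
connection form, since the $\chi_i$ are equivariant. Local sections of
$\hat P\to\hat M/S$ are transversals, and any two of them differ locally by a
map into $S\times N\times K$. Hence they induce the same metric and the same
connection.
\end{proof}

\section{Proof of Theorem~\ref{th:main}}\label{se:5}
\textbf{\boldmath In this section $(M,\nabla)$ is a simply connected geometry
with parallel torsion.} This is no restriction for Part~(a). We fix $p\in M$,
put $V:=T_pM$ and apply Theorem~\ref{th:decomposition} to $T:=T_p$.

Let $H$ be the compact connected group with Lie algebra $\fh$. Among the
orthonormal frames $V\to T_qM$ in which the torsion equals $T$, let $P$ be the
connected component of $u_0:=\Id_V$. Since $T$ is parallel and $M$ is simply
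connected, $\pi:P\to M$ is a principal $H$-bundle to which $\nabla$ reduces.
Its soldering form and connection form satisfy
\begin{equation}\label{eq:structure}
d\theta+\omega\wedge\theta=T(\theta,\theta)\;,\qquad
d\omega+[\omega,\omega]=R(\theta,\theta)\;,
\end{equation}
where $R:P\to\Lambda^2V^*\otimes\fh$ is equivariant.

\subsection{The structure equations}
\begin{proposition}\label{p:structure}
There is a gluing datum with torsion $T$, depending only on $T$, and a coframe
$(\theta_i,\upsilon_i,\eta)$ on $P$ with values in
$\bigoplus_i(V_i\oplus\fn_i)\oplus\fg$, such that
\begin{gather}
\theta=\eta_W+\sum_i\theta_i\;,\qquad
\omega=\eta_\fk+\sum_i\big(\upsilon_i+\chi_i(\theta)\big)\;,\label{eq:S0}\\
d\theta_i+(\upsilon_i+\rho_i(\eta))\wedge\theta_i
 =\bar t_i(\theta_i,\theta_i)\;,\label{eq:S1}\\
d\upsilon_i+[\upsilon_i,\upsilon_i]=C_i(\theta_i,\theta_i)\;,\label{eq:S2}\\
d\eta+[\eta,\eta]=\sum_i\Omega_i(\theta_i,\theta_i)\label{eq:S3}
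\end{gather}
for certain functions $C_i:P\to\Lambda^2V_i^*\otimes\fn_i$.
\end{proposition}

\begin{proof}
\textbf{Step 1: the coframe.}
Let $\fk$ be the orthogonal complement of $\fn$ in $\fh$ with respect to the
trace form. It is an ideal which commutes with $\fn$, so $k|V_i\in D_i$ for
$k\in\fk$. For type ($\C$) we have $J\in\fn_i$, and hence $k|V_i=0$.

Since $\nabla T=0$, the first Bianchi identity reads
$\cyc R(x,y)z=\cyc T(T(x,y),z)$. Two $\fh$-valued solutions of this equation
differ by an element of $\cK(\fh)$, whose values lie in $\fn$. Consequently the
$\fk$-component $R_\fk$ of $R$ is constant on $P$ and is determined by $T$.
Being equivariant, it is $H$-invariant. As $\fn$ acts trivially on $\fk$, the
argument for Theorem~\ref{th:decomposition}~(b) shows that $R_\fk$ vanishes on
$W\times V_i$, and on $V_i\times V_j$ for $i\neq j$.

On $\fg:=\fk\oplus W$ we define the skew product
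\[
[k+w,k'+w']:=[k,k']-R_\fk(w,w')+kw'-k'w-T(w,w')\;.
\]
For $x,y\in V_i$ we put $\Omega_i(x,y):=R_\fk(x,y)+T(x,y)_W\in\fg$. For type
($\C$) we write $\tau_i(w)=\beta_i(w)J-\rho_i(w)$ with real numbers
$\beta_i(w)$ and $\rho_i(w)$, and we put $\rho_i(\fk):=0$. The form $\beta_i$ is
$\fk$-invariant, since $T$ is. For the other types we put
$\rho_i(k+w):=k|V_i-\tau_i(w)$. In each case $\rho_i$ takes values in a
subalgebra of $D_i$ which meets $\fn_i$ only in $0$, and its real part vanishes
on $\fk$.

Now Eq.~\eqref{eq:S0} defines a coframe $(\theta_i,\upsilon_i,\eta)$. The
$V_i$-component of the first equation in~\eqref{eq:structure} is
Eq.~\eqref{eq:S1}. Its $W$-component and the $\fk$-component of the second
equation together form Eq.~\eqref{eq:S3}. Below we evaluate forms on constant
fields and omit the hats.

\textbf{Step 2: differentiating Eq.~\eqref{eq:S3}.}
We obtain
\[
\cyc\,[d\eta(a,b),\eta(c)]=\sum_i\cyc\Omega_i\big(d\theta_i(a,b),\theta_i(c)\big)\;.
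\]
For $a,b,c\in\fg$ this is the Jacobi identity of $\fg$. For $\xi\in\fg$ and
$x,y\in V_i$ it is Eq.~\eqref{eq:E2}. For $x,y,z\in V_i$ it says that
\begin{equation}\label{eq:closed}
\cyc\Omega_i(\bar t_i(x,y),z)=0\;.
\end{equation}
The form $\Omega_i$ is $\fn_i$-invariant, and the invariant real 2-forms on
$V_i$ correspond to the imaginary elements of $D_i$. Hence $\Omega_i=0$ for the
types ($\R$), (Lie) and ($\Gtwo$), and $\Omega_i=\Phi_i\circ\varpi_i$ with a
unique linear map $\Phi_i$ for the types ($\C$) and ($\HH$). For type (NK) we
have $\Omega_i(x,y)=\ip{Jx}{y}\,\xi_0$ for some $\xi_0\in\fg$. Since
$\ip{Jt_i(x,y)}{z}$ is a non-zero 3-form, Eq.~\eqref{eq:closed} forces
$\xi_0=0$.

\textbf{Step 3: differentiating Eq.~\eqref{eq:S1}.}
Put $\alpha:=\upsilon_i+\rho_i(\eta)$ and
$\Theta:=d\upsilon_i+[\upsilon_i,\upsilon_i]$. Furthermore, let
$\delta(\xi,\xi'):=[\rho_i\xi,\rho_i\xi']-\rho_i[\xi,\xi']$. By
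Eq.~\eqref{eq:S3},
\begin{equation}\label{eq:cR}
\cR:=d\alpha+[\alpha,\alpha]
=\Theta+\Big(\delta(\eta,\eta)+\sum_j\rho_i\Omega_j(\theta_j,\theta_j)\Big)\;.
\end{equation}
Here $\Theta$ takes values in $\fn_i$, and the term in brackets takes values in
a subalgebra which meets $\fn_i$ only in $0$. The derivative of
Eq.~\eqref{eq:S1} is
\begin{equation}\label{eq:Bianchi}
\cR\wedge\theta_i=d\big(\bar t_i(\theta_i,\theta_i)\big)
+\alpha\wedge\bar t_i(\theta_i,\theta_i)\;.
\end{equation}

Let $a,b$ be constant fields in $\ker\theta_i$, and let $x,y\in V_i$. Evaluating
Eq.~\eqref{eq:Bianchi} on $(a,b,x)$ gives $\cR(a,b)=0$. By Eq.~\eqref{eq:cR}, it
follows that $\Theta(a,b)=0$, that $\rho_i$ is a homomorphism, and that
$\rho_i\circ\Omega_j=0$ for $j\neq i$. Evaluating on $(a,x,y)$ gives
\begin{equation}\label{eq:alternation}
\Theta(a,x)\,y-\Theta(a,y)\,x=(e\cdot\bar t_i)(x,y)
\qquad\text{with }e:=\rho_i(\eta(a))\;,
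\end{equation}
where $(e\cdot t)(x,y):=e\,t(x,y)-t(ex,y)-t(x,ey)$. Recall that the alternation
map $V_i^*\otimes\so(V_i)\to\Lambda^2V_i^*\otimes V_i$ is injective. If
$\bar t_i=0$, we conclude that $\Theta(a,x)=0$.

If $\bar t_i\neq0$, write $e=\lambda+\mu J$, with $\mu=0$ for type ($\Gtwo$).
For type (NK), the map $t_i$ is antilinear in each argument. So in both cases
$t':=e\cdot t_i=(-\lambda+3\mu J)\,t_i$ is an invariant 3-form. By
Eq.~\eqref{eq:alternation}, $\Theta(a,x)=\frac12t'(x,\cdot)$. Thus
$x\mapsto t'(x,\cdot)$ is an equivariant map from $V_i$ to $\fn_i$. It vanishes,
because $\fn_i$ is simple and $\dim V_i<\dim\fn_i$. Hence $e=0$ and
$\Theta(a,x)=0$.

This proves Eq.~\eqref{eq:S2}, and it shows that $\rho_i$ takes values in
$\fe_i$.

\textbf{Step 4: the map $\psi:=\rho_i\circ\Phi_i$.}
It remains to prove that $\psi=c_i\,\Id$ for the types ($\C$) and ($\HH$). We
omit the index $i$. Choose $a_0\in\fd$ with $\lambda(\Phi a)=\ip{a_0}{a}$ for
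all $a\in\fd$. As $\rho$ is a homomorphism, $\lambda$ vanishes on commutators.
Applying $\lambda$ to Eq.~\eqref{eq:E} with $a=a_0$ and $\xi=\Phi a_0$, we get
$2|a_0|^4=0$. Thus $\psi$ has imaginary values. For type ($\C$) the map $\rho$
is real, so $\psi=0$.

For type ($\HH$), Eq.~\eqref{eq:Bianchi} shows that $C+\psi\circ\varpi$ is an
algebraic curvature tensor on $V_i$. So it is a symmetric operator on
$\Lambda^2V_i$. Since $\fsp(m)\bot\fd$, its compression to $\fd$ is a non-zero
multiple of $\psi$. Hence $\psi$ is symmetric, and we may assume that
$\psi(J_a)=\mu_aJ_a$ and $J_1J_2=J_3$. Computing $[\Phi J_1,\Phi J_2]$ from
Eq.~\eqref{eq:E} in both possible ways, we obtain
\[
(\mu_1-\mu_2)\,\Phi(J_3)=0\;,
\]
together with the cyclic permutations of this equation.

Suppose that $\mu_1\neq\mu_2$. Then $\Phi(J_3)=0$, so $\mu_3=0$. One of
$\mu_1,\mu_2$ is non-zero, say $\mu_1$. Then also $\Phi(J_2)=0$, and
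$\ker\Phi=\R J_2+\R J_3$. By Eq.~\eqref{eq:E}, this kernel is invariant under
$\ad\rho(\fg)$. Therefore $\rho(\fg)\subset D:=\R+\R J_1$. Thus $D$ contains
$\tau_i(W)$ and $\sigma_i(W)$, and Lemma~\ref{le:centralizer} gives
$\fn_i=\fu(2m)$, a contradiction. The other pairs of indices are treated alike.
Hence $\psi=c_i\,\Id$.

All ingredients of the datum were defined in terms of $T$ and $R_\fk$, and so
they depend only on $T$.
\end{proof}

\subsection{Integration of the structure equations}
Put $\fa_i:=V_i\oplus\fn_i\oplus\fs_i$. For constant fields, the coframe applied
to $[\hat a,\hat b]$ is minus its exterior derivative applied to
$(\hat a,\hat b)$. Recall also that $\rho_j(\fs_i)=0$ and $[\fs_i,\fs_j]=0$ for
$i\neq j$. Hence Eqs.~\eqref{eq:S1}--\eqref{eq:S3} yield the following.

\begin{lemma}\label{le:commute}
\begin{enumerate}
\item The constant fields of $\fa_i$ span an involutive distribution. They
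commute with those of $\fa_j$ for $j\neq i$.
\item The constant fields of $\fg$ form an action of $\fg$, which commutes with
the action of $\fn$. The constant fields of $\fn$ and $\fk$ are the fundamental
fields of $P$.
\end{enumerate}
\end{lemma}

Let $P_i\subset P$ be the leaf through $u_0$ of the distribution in~(a), with
its leaf topology. The compact group $N_i$ acts freely on it. The restrictions
of $\theta_i$, $\upsilon_i$ and $\eta$ to $P_i$ satisfy Eq.~\eqref{eq:block}.
Therefore $Q_i:=P_i/N_i$ is a block, and $\hat P$ is defined.

\begin{proof}[Proof of Theorem~\ref{th:main}]
For~(b): Since $M$ is complete and $H$ is compact, the metric
$|\theta|^2+|\omega|^2$ on $P$ is complete. By Eq.~\eqref{eq:S0}, so is the
metric which makes our coframe orthonormal. Consequently the leaves $P_i$ and
the blocks $Q_i$ are complete. Moreover, every differential equation which
prescribes the coframe components of a curve in $P$ or $P_i$ is solvable for all
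times. In particular, the action of $\fg$ integrates to a right action of $G$
on $P$. By Cartan's formula, $g\in G$ pulls $(\theta_i,\upsilon_i,\eta)$ back to
$(\rho_i(g)^{-1}\theta_i,\upsilon_i,\Ad(g)^{-1}\eta)$.

The map $G\to M$, $g\mapsto\pi(u_0g)$ has constant rank. The kernel of its
differential is the left-invariant distribution of $\fk$. Hence $K$ is a
component of a level set, and so it is closed.

Let $\Gamma_i$ be the group of diffeomorphisms of $P$ generated by the flows of
the constant fields of $\fa_i$. Then $P_i=\Gamma_iu_0$, and these groups commute
with each other by Lemma~\ref{le:commute}. Hence
\[
f:P_1\times\cdots\times P_r\to P\;,\qquad
f(\gamma_1u_0,\ldots,\gamma_ru_0):=\gamma_1\cdots\gamma_ru_0
\]
is well defined. Indeed, $\gamma_i$ may be moved to the right end of the
product, so that only $\gamma_iu_0$ matters. The map $f$ is smooth, as one sees
in the charts $\fa_i\ni a\mapsto\mathrm{Fl}^{\hat a}_1(\gamma_iu_0)$ given by
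the flows. As a function of the $i$-th variable, $f$ is the restriction of a
diffeomorphism which preserves the constant fields of $\fa_i$. Therefore
$f^*\theta_i=\theta_i$, $f^*\upsilon_i=\upsilon_i$ and
$f^*\eta=\sum_i\zeta_i$. For
\[
\Pi:\hat P\to P\;,\qquad\Pi(u_1,\ldots,u_r,g):=f(u_1,\ldots,u_r)\,g
\]
we thus obtain, by Eqs.~\eqref{eq:hat1}, \eqref{eq:hat2} and~\eqref{eq:S0},
\begin{equation}\label{eq:pullback}
\Pi^*\theta_i=\hat\theta_i\;,\quad\Pi^*\upsilon_i=\upsilon_i\;,\quad
\Pi^*\eta=\hat\eta\;,\quad\Pi^*\theta=\hat\theta\;,\quad
\Pi^*\omega=\hat\omega\;.
\end{equation}
In particular, $\Pi$ is a submersion which is constant on the $S$-orbits.

I claim that $\Pi$ is a fibre bundle. The distribution
$\zeta_1=\cdots=\zeta_r=0$ is complementary to its fibres, so by Ehresmann's
theorem it suffices to lift curves along this distribution. Let $u(s)$ be a
curve in $P$, with a given initial point in $\hat P$ above $u(0)$. First solve
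$g^{-1}\dot g=\eta(\dot u)$ in $G$. Then solve
\[
\theta_i(\dot u_i)=\rho_i(g)\,\theta_i(\dot u)\;,\qquad
\upsilon_i(\dot u_i)=\upsilon_i(\dot u)\;,\qquad\zeta_i(\dot u_i)=0
\]
in $P_i$. The solutions exist on the whole parameter interval. By
Eq.~\eqref{eq:pullback}, the curve $\Pi(u_1,\ldots,u_r,g)$ has the same coframe
components and the same initial point as $u$, so it equals $u$. This proves the
claim.

It follows that $\pi\circ\Pi:\hat P\to M$ is a surjective fibration. Its fibres
are connected, since $\hat P$ is connected and $M$ is simply connected. The
form $\hat\theta$ vanishes on the orbits of the connected group
$S\times N\times K$, which acts locally freely and whose dimension is
$\dim\hat P-\dim M$. Hence these orbits are the fibres. In other words,
$\pi\circ\Pi$ induces a submersion $\hat M\to M$ whose fibres are the
$S$-orbits. By Eq.~\eqref{eq:pullback}, the metric and the connection of $M$ are
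those of Theorem~\ref{th:gluing}~(b).

For~(a): We use local flows and the local action of $G$ instead. Then $f$ and
$\Pi$ are still defined near $(u_0,\ldots,u_0)$ and $(u_0,\ldots,u_0,1)$, and
Eq.~\eqref{eq:pullback} holds there for the same reasons. Let $M'$ be a small
transversal through the latter point. Since $\Pi^*\theta=\hat\theta$ is a
coframe on $M'$, the map $\pi\circ\Pi|M'$ is an isometry onto a neighbourhood of
$p$. It preserves the connections because $\Pi^*\omega=\hat\omega$.
\end{proof}

\section{Proof of Corollaries~\ref{co:skew} and~\ref{co:model}}\label{se:6}
\begin{proof}[Proof of Corollary~\ref{co:skew}]
Every $t_i$ in Table~\ref{ta:types} is a 3-form. Hence the tensor~\eqref{eq:T}
is skew if and only if $\ip{[w,w']_W}{w''}$ is a 3-form on $W$ and
$\tau_i=\sigma_i$ for all $i$. The first condition says that $G/K$ is naturally
reductive. The second one forces $\lambda_i=0$, because $\sigma_i$ has imaginary
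values. For the types ($\C$) and ($\HH$) it is equivalent to
Eq.~\eqref{eq:skew}. This proves the converse assertion.

Now let the datum come from Proposition~\ref{p:structure}. If $i$ is not of
type ($\HH$) and $\Phi_i=0$, then $\rho_i$ and $\beta_i$ vanish as well. By
Eqs.~\eqref{eq:hat1} and~\eqref{eq:hat2}, the block $Q_i$ is then a direct
factor, of one of the kinds (a)--(c). The remaining blocks of type ($\C$) are
Sasakian.

Let $i$ be of type ($\HH$). By Lemma~\ref{le:centralizer}, the space
$\rho_i(W)=\tau_i(W)=\sigma_i(W)$ is not contained in a copy of $\C$. Hence
$\rho_i(\fg)=\mathrm{Im}\,\HH$ and $\Phi_i\neq0$. By Eq.~\eqref{eq:E},
$\ker\Phi_i$ is an ideal of $\mathrm{Im}\,\HH$, so it is zero. Thus
$\dim\fs_i=3$, and $Q_i$ is 3-$(\alpha,\delta)$-Sasakian.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:model}]
We keep the datum of Theorem~\ref{th:main} and choose new blocks, for which
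$P_i$ is a Lie group with a left-invariant coframe. If $\bar t_i=0$ and $c_i=0$,
we take $C_i=0$; then Eq.~\eqref{eq:block} is the Maurer--Cartan equation of
$N_i\ltimes L_i$, where $L_i$ is a nilpotent group with Lie algebra
$V_i\oplus\fs_i$. If $c_i\neq0$, we take $\Sp(m+1)$ or $\Sp(m,1)$, which lie over
the quaternionic projective or hyperbolic space of suitable curvature. For the
types (NK) and ($\Gtwo$) we take $\Gtwo\to\mathrm{S}^6$ and
$\mathrm{Spin}(7)\to\mathrm{S}^7$, suitably scaled.

In each case $C_i$ is constant and
$C_i(\theta_i,\theta_i)=C_i(\hat\theta_i,\hat\theta_i)$. For $c_i\neq0$ this
holds because $\lambda_i=0$ and $C_i$ is $\Sp(1)$-invariant. Together with
Eqs.~\eqref{eq:glued1} and~\eqref{eq:glued2}, this shows that
$d\hat\omega+[\hat\omega,\hat\omega]=R(\hat\theta,\hat\theta)$ with a constant
tensor $R$. Being equivariant, $R$ is invariant under $\fn\oplus\fk$. So every
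transversal has torsion $T$ and satisfies $\nabla R=0$. It is locally
homogeneous by~\cite{AS}.
\end{proof}

\appendix
\section{Irreducible holonomy representations}
\begin{lemma}\label{le:holonomy}
Each of the algebras $\fu=\so(m)$, $\fu(m)$, $\fsp(m)$, in its standard
representation, is spanned by the values of the elements of $\cK(\fu)$.
\end{lemma}
\begin{proof}
They are the holonomy algebras of $\mathrm{S}^m$, of $\C\mathrm{P}^m$ and of the
Calabi metric on $T^*\C\mathrm{P}^m$; see~\cite[Ch.~10 and~14]{Be}. Now apply
the holonomy theorem of Ambrose and Singer.
\end{proof}

We use the following two published results.
\begin{itemize}
\item (Berger, Simons~\cite{Si}; cf.~\cite[Ch.~10]{Be}.) Let
$\fn\subset\so(V)$ be non-zero, irreducible and spanned by the values of
$\cK(\fn)$. Then $\fn$ is the isotropy algebra of an irreducible symmetric
space, or its connected group is transitive on the unit sphere. The transitive
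groups are $\mathrm{SO}(m)$, $\mathrm{U}(m)$, $\mathrm{SU}(m)$, $\Sp(m)$,
$\Sp(m)\mathrm{U}(1)$, $\Sp(m)\Sp(1)$, $\Gtwo$, $\mathrm{Spin}(7)$ and
$\mathrm{Spin}(9)$.
\item (Laquer~\cite{L1,L2}.) For the isotropy representation $V$ of an
irreducible, simply connected symmetric space of compact type, every invariant
bilinear map $V\times V\to V$ is symmetric, unless the space is a simple Lie
group. In that case the skew invariant maps are the multiples of the Lie
bracket.
\end{itemize}

\begin{lemma}\label{le:cubic}
Let $\fn\subset\so(V)$ be non-zero, irreducible and spanned by the values of
$\cK(\fn)$. Let $t:V\times V\to V$ be a non-zero, skew, $\fn$-invariant bilinear
map. Then $(V,\fn,t)$ is of type {\rm(Lie)}, {\rm(NK)} or {\rm($\Gtwo$)}.
\end{lemma}
\begin{proof}
If $\fn$ is the isotropy algebra of a symmetric space, we may assume by duality
that this space is compact. Then Laquer's theorem gives type (Lie).

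Otherwise we go through the transitive groups. A group which contains $-\Id$
has no invariant 3-tensor. This leaves $\mathrm{SO}(m)$, $\mathrm{SU}(m)$ with
$m\geq3$, and $\Gtwo$. The group $\mathrm{SO}(m)$ has an invariant 3-tensor only
for $m=3$, which gives type (Lie). The centre of $\mathrm{SU}(m)$ acts on the
complexified 3-tensors with the weights $\pm1$ and $\pm3$. Hence $m=3$, and the
invariants are the real parts of the complex volume forms. For $\Gtwo$, the
module $\R^7$ occurs exactly once in $\Lambda^2\R^7$, so $t$ is a multiple of
the cross product.
\end{proof}

\end{document}
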